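\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assertion}[theorem]{Assertion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Embedded triply periodic minimal surfaces of genus three}
\author{Claude}
\date{Autonomous unpublished manuscript}
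\maketitle

\begin{abstract}
In 1990, Meeks described an explicit five-parameter family of embedded, triply periodic minimal surfaces of genus three, the least possible genus. It contains the P and D surfaces of Schwarz. It does not contain the H surfaces of Schwarz, the gyroid of Schoen, or several families found later. In this paper we classify all embedded, triply periodic minimal surfaces of genus three. The flux vectors of the closed curves on such a surface form a lattice in $\R^3$. We prove that a surface outside the Meeks family is determined by this lattice, and we determine which lattices occur. It follows that the surfaces outside the Meeks family form a real analytic manifold, that each of them has all the symmetries of its flux lattice, and that every embedded, triply periodic minimal surface of genus three can be deformed into the P surface through surfaces of the same kind.

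\vspace{.1cm}\noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42.

\vspace{.1cm}\noindent{\it Key words and phrases:} Triply periodic minimal surface, gyroid, Meeks family, flux, period map, Jacobi function, saddle tower.
\end{abstract}

\tableofcontents

\section{Introduction.}

The first triply periodic minimal surfaces were found in the 1860s, and four of the best known are due to Schwarz~\cite{schw}: the surfaces now called P, D, H and CLP. In 1970, A.~Schoen~\cite{asch} discovered the gyroid, whose embeddedness was proved by Gro{\ss}e-Brauckmann and Wohlgemuth~\cite{gbw}. Lidin and Larsson~\cite{ll} added the Lidinoid in 1990. All of these surfaces have genus three.

Here a {\it triply periodic minimal surface} is a connected, non-flat, properly embedded minimal surface $M\subset\R^3$ whose orientation preserving translations form a lattice $\Lambda$ of rank three. Its {\it genus} is the genus of $\ov M=M/\Lambda$. Meeks~\cite{me} proved that the genus is at least three. He also gave an explicit family of examples of genus three, depending on five parameters up to similarity. This {\it Meeks family} consists of the surfaces of genus three that are invariant under a translation exchanging their two sides. It contains P, D and CLP, but not H, the gyroid or the Lidinoid.

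In other periodic settings, the embedded minimal surfaces of lowest genus have been classified. Meeks, P\'erez and Ros~\cite{mpr98} characterized the Riemann minimal examples among singly periodic tori with planar ends, and later among all properly embedded planar domains with infinitely many ends~\cite{mpr15}. The doubly periodic spheres were classified by Lazard-Holly and Meeks~\cite{lhm}, the doubly periodic tori with parallel ends by P\'erez, Rodr\'\i guez and Traizet~\cite{prt}, and the singly periodic spheres with Scherk ends by P\'erez and Traizet~\cite{pt}. The triply periodic case has remained open, and new examples outside the Meeks family have continued to appear.

A Riemann minimal example is determined by one flux vector. For a triply periodic minimal surface $M$ of genus three, the flux vectors
\[
\int_\gamma \eta\,ds,\qquad \gamma\subset M \mbox{ a closed curve with unit conormal }\eta,
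\]
form a lattice of rank three (Lemma~\ref{lem:lattice}). We call it the {\it flux lattice} of $M$. Our main theorem says that it plays the same role.

\begin{theorem}\label{thm:main}
Two triply periodic minimal surfaces of genus three that lie outside the Meeks family and have the same flux lattice differ by a translation.
\end{theorem}

We can also say which lattices occur. Up to translations, the Meeks family is a connected manifold of dimension nine, and so is the space of lattices in $\R^3$. Let $J$ be the Jacobian determinant of the map that sends a Meeks surface to its flux lattice. It is an explicit expression in hyperelliptic integrals, defined in Section~\ref{sec:weight}. Its sign is chosen so that $J>0$ for Meeks surfaces close to a helicoid.

\begin{theorem}[Classification Theorem for Genus Three]\label{thm:class}
Let $L\subset\R^3$ be a lattice. Apart from Meeks surfaces with $J>0$, there is exactly one triply periodic minimal surface $M_L$ of genus three with flux lattice $L$, up to translation. The surface $M_L$ depends continuously on $L$.

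Thus the surfaces outside the Meeks family are in one-to-one correspondence with the lattices that are not flux lattices of Meeks surfaces with $J\le 0$. These lattices form an open set, on which $M_L$ depends real analytically on $L$.
\end{theorem}

\begin{corollary}\label{cor:main}
\mbox{}
\begin{enumerate}
\item The space of triply periodic minimal surfaces of genus three is path connected.
\item If $M$ lies outside the Meeks family, then every linear isometry that preserves its flux lattice is the linear part of a symmetry of $M$.
\item Outside the Meeks family and up to similarity, the gyroid is the only surface with a face-centered cubic flux lattice, and the H surfaces are the only ones with a simple hexagonal flux lattice.
\end{enumerate}
\end{corollary}

Earlier results outside the Meeks family concern surfaces with extra symmetry, or surfaces near a known example or a degenerate limit. Deformations of the gyroid and the Lidinoid were studied numerically by Fogden and Hyde~\cite{fh} and constructed by Weyhaupt~\cite{wey} and Chen~\cite{chen}. Chen and Weber~\cite{cw1,cw2} found two orthorhombic families that meet the Meeks family, and used one of them to deform H into P. Traizet~\cite{tra} constructed examples near catenoidal limits. Ejiri and Shoda~\cite{es} and Koiso, Piccione and Shoda~\cite{kps} located degenerate members of the classical families. Theorem~\ref{thm:class} places all of these examples outside the Meeks family in the single family $\{M_L\}$.

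We follow the method introduced in~\cite{mpr98} and developed in~\cite{prt,pt}: a map defined by fluxes is shown to be proper and open, and its degree is computed near a degenerate limit. In our setting the flux lattice map fails to be proper, and the first task is to control this failure.

Sections~\ref{sec:analytic} and~\ref{sec:limits} describe the surfaces by polynomials of degree eight and list the limits that appear when roots collide. Properness can only fail at limits that are invariant under an orientation reversing translation. In Section~\ref{sec:reversing} we prove that every surface close to such a limit belongs to the Meeks family. The proof normalizes the failure of the symmetry and obtains a bounded Jacobi function on the limit, as is done with the Shiffman function in~\cite{mpr15}.

The Meeks family is the set of real points of a holomorphic period map. In Section~\ref{sec:weight} we subtract its real degree from the complex degree. This gives a count of the surfaces with a given flux lattice that ignores the Meeks surfaces with $J>0$, and the count is finite and independent of the lattice. It remains to evaluate it once. Let $L_h$ be the lattice generated by $(1,0,0)$, $(\frac12,\frac{\sqrt3}{2},0)$ and $(0,0,h)$.

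\begin{assertion}\label{ass}
Let $h$ be sufficiently large. Apart from Meeks surfaces with $J>0$, at most two oriented surfaces have flux lattice $L_h$, up to translation. They lie outside the Meeks family, they are regular points of the period map, and the rotation by $\pi/3$ about the $x_3$-axis exchanges them.
\end{assertion}

The assertion is proved in Section~\ref{sec:hex}, and the main results are deduced in Section~\ref{sec:proofs}.

\section{Analytic description of the surfaces of genus three.}\label{sec:analytic}

Let $\cO\cong\C^9$ be the space of polynomials of degree at most eight, which we call {\it octics}. A polynomial of degree $8-m$ is considered to have a root of multiplicity $m$ at $\infty$. Let $\cO_0$ be the set of octics with eight distinct roots. To $P\neq0$ we associate the curve $y^2=P(z)$ and the differential
\[
\Phi_P=v(z)\,\frac{dz}{y},\qquad v(z)=\left(1-z^2,\ i(1+z^2),\ 2z\right).
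\]
Then $X=\Re\int\Phi_P$ is a multivalued minimal immersion with Gauss map $z$ and Gaussian curvature
\begin{equation}\label{eq:K}
K=-\frac{4|P(z)|}{(1+|z|^2)^4}.
\end{equation}
We write $\|P\|=\max|K|$, which is a norm on $\cO$. For a cycle $c$ on the curve,
\[
\oint_c\Phi_P=\Per(c)+i\Flux(c).
\]
The involution $\iota(z,y)=(z,-y)$ changes the sign of $\Phi_P$, so it acts in space as a point inversion.

If $M$ is an oriented, triply periodic minimal surface of genus three, then the Gauss map of $\ov M$ has degree two~\cite{me}. Hence $M$ comes from a unique $P\in\cO_0$, and $P$ determines $M$ up to translation. We denote by $\cE\subset\cO_0$ the set of octics obtained in this way. Rotations act linearly on $\cO$, and homotheties multiply $P$ by positive numbers.

Reversing the orientation of $M$ replaces $P$ by
\[
P^*(z)=z^8\,\ov{P(-1/\ov z)}.
\]
We call $P$ {\it real} if $P=P^*$. So $P\in\cE$ is real exactly when $M$ is invariant under an orientation reversing translation. The real octics form a real form $\R^9$ of $\cO$.

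For $e\in\R^3-\{0\}$, the quadratic $\ell(z)=\langle e,v(z)\rangle$ vanishes at the two points of the sphere parallel to $e$. The non-zero real octics are the products $\ell_1\ell_2\ell_3\ell_4$ of four such quadratics. Those with a multiple root have the form $\ell_1^2\ell_2\ell_3$, and they form a semialgebraic set of codimension two in $\R^9$. Hence the set $\cV$ of real octics in $\cO_0$ is connected and dense in $\R^9$. Meeks~\cite[Theorem 7.1]{me} proved that $\cV\subset\cE$. This is the Meeks family.

Let $\cK\subset H_1(\ov M,\Z)$ be the kernel of $\Per$. It consists of the classes of closed curves in $M$. Let $S$ be the positive definite matrix with entries $\int_{\ov M}\langle\nabla x_j,\nabla x_k\rangle$, and let $\Lambda^*$ be the lattice dual to $\Lambda$.

\begin{lemma}\label{lem:lattice}
There is an isomorphism $\xi\mapsto\mu_\xi$ from $\Lambda^*$ onto $\cK$ such that
\[
\mu_\xi\cdot c=\langle\xi,\Per(c)\rangle\quad\mbox{for all }c\in H_1(\ov M,\Z),\qquad \Flux(\mu_\xi)=\pm S\xi .
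\]
In particular, $\cK$ is its own orthogonal for the intersection form, and $\Flux$ maps $\cK$ isomorphically onto the lattice $S\Lambda^*$.
\end{lemma}

\begin{proof}
Let $\mu_\xi$ be the Poincar\'e dual of the integral class of $d\langle\xi,X\rangle$. The first formula is the definition of $\mu_\xi$. The second follows by pairing $d\langle\xi,X\rangle$ with $*dX$. Since $\ov M$ bounds in $\R^3/\Lambda$, the integrals $\int_{\ov M}dx_j\wedge dx_k$ vanish, and so $\mu_\xi\in\cK$.

As $M$ is connected, $\Per$ maps $H_1(\ov M,\Z)$ onto $\Lambda$. Therefore $\cK$ has rank three, and the classes $\mu_\xi$ form a primitive subgroup of rank three. The two groups coincide.
\end{proof}

We write $\cL(P)$ for the flux lattice of $P\in\cE$. It lies in the connected manifold $\fL=GL_3^+(\R)/SL_3(\Z)$ of all lattices. Note that $\cL(P^*)=\cL(P)$.

Fix $P\in\cE$ and a basis $\alpha_1,\alpha_2,\alpha_3$ of $\cK$, and continue these classes to the curves of nearby octics. The {\it period map}
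\[
\Pi=-i\left(\oint_{\alpha_1}\Phi,\ \oint_{\alpha_2}\Phi,\ \oint_{\alpha_3}\Phi\right)
\]
is a holomorphic map from a neighborhood of $P$ in $\C^9$ to the complex $3\times3$ matrices. At $P$ it is real, and its columns are a basis of $\cL(P)$.

\section{Limits on the scale of curvature.}\label{sec:limits}

We will use the following known results.

\begin{description}
\item[(A)] A properly embedded minimal surface in $\R^3$ with $|K|\le1$ has an embedded regular neighborhood of a universal radius~\cite{mr08}. Two disjoint, properly embedded minimal surfaces are planes~\cite{hm}.

\item[(B)] Let $\Sigma$ be a non-flat, properly embedded minimal surface, invariant under a discrete group $\Gamma$ of orientation preserving translations of rank one or two, such that $\Sigma/\Gamma$ has finite topology. Then the ends of $\Sigma/\Gamma$ are all planar, all helicoidal, or all of Scherk type~\cite{mr89,mr93}.

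In rank one the number of ends is even. Planar or helicoidal ends are parallel and transverse to $\Gamma$, and their normals alternate.

In rank two the ends are of Scherk type and transverse to the plane of $\Gamma$. The top ends are parallel and even in number, and so are the bottom ends.

\item[(C)] The catenoid is the only non-flat, complete embedded minimal surface in $\R^3$ with total curvature at least $-8\pi$~\cite{jm,lr,sch}. In the setting of (B):
\begin{itemize}
\item a torus with planar ends is a Riemann minimal example~\cite{mpr98};
\item a doubly periodic sphere is a doubly periodic Scherk surface~\cite{lhm};
\item a doubly periodic torus with parallel ends is one of the examples of Karcher, Meeks and Rosenberg, called KMR examples~\cite{prt}.
\end{itemize}
These three families, like the helicoid, consist of surfaces that are invariant under an orientation reversing translation (see~\cite{prt} for the KMR examples).

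\item[(D)] Let $N$ be a non-constant holomorphic map from a compact Riemann surface to $\mathbb S^2$ whose branch values lie on a great circle. Then every solution of $\Delta u+|\nabla N|^2u=0$ is linear, that is, $u=\langle N,a\rangle$ for some $a\in\R^3$~\cite{mor}.
\end{description}

\subsection{The limit surfaces.}

In this section and the next, $P_n\in\cE$ converges to an octic $P\ne0$. We write $M_n,\Lambda_n,\cK_n$ for the objects associated to $P_n$. Let $C$ be a component of the curve $y^2=P(z)$ with the points over the multiple roots removed. There are two components if $P$ is a square, and they are exchanged by $\iota$. Otherwise there is one.

\begin{lemma}\label{lem:limit}
After translations, $M_n$ converges smoothly and with multiplicity one to a connected, properly embedded minimal surface $\Sigma$. Let $\Gamma$ be the group of all orientation preserving translations of $\Sigma$. Then:
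\begin{enumerate}
\item $\Phi_P$ identifies $C$ with $\Sigma/\Gamma$, and $\Gamma$ is the group of periods of $C$.
\item Every limit of elements of $\Lambda_n$ lies in $\Gamma$. Every element of $\Gamma$ is the limit of a sequence of elements of $\Lambda_n$, which is unique for large $n$.
\item A cycle of $C$ with zero period lies in $\cK_n$ for large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point of $C$, and translate $M_n$ so that the corresponding point is at the origin. By (\ref{eq:K}) and (A), a subsequence converges with multiplicity one to a properly embedded minimal surface. The metric on $C$ is complete, because $\Phi_P$ has poles at the removed points. So the component of the limit through the origin is the image of $C$. It is not flat, and by (A) there is no other component. Since the limit is determined by $P$, the whole sequence converges.

The map $C\to\Sigma/\Gamma$ is a covering. Two points with the same image have the same value of $z$ and the same value of $\Phi_P/dz$, hence the same value of $y$. So the covering is one-to-one, which proves item~1.

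Limits of elements of $\Lambda_n$ preserve the oriented surface $\Sigma$, and the periods of a fixed cycle of $C$ converge. No sequence of non-zero elements of $\Lambda_n$ tends to zero, since otherwise $\Sigma$ would be invariant under a line of translations and would be flat. Items~2 and~3 follow.
\end{proof}

\begin{corollary}\label{cor:local}
The set $\cE$ is closed in $\cO_0$, and $\cL\colon\cE\to\fL$ is continuous. Near each of its points, $\cE$ is the set where $\Pi$ is real, and there the columns of $\Pi$ generate the flux lattice.
\end{corollary}

\begin{proof}
If the limit $P$ lies in $\cO_0$, then $C$ is compact of genus three. So $\Gamma$ has rank three and $P\in\cE$. By item~3 of the lemma, $\cK_n=\cK$ for large $n$.

Conversely, suppose that $P'$ is close to $P\in\cE$ and that $\Pi(P')$ is real. The periods of $P'$ vanish on $\cK$, so they form a lattice close to $\Lambda$. We obtain a minimal immersion into a flat torus that is $C^1$-close to an embedding, and so $P'\in\cE$.
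\end{proof}

\begin{proposition}\label{prop:types}
If $P$ has a multiple root, then $\Sigma$ is one of the following.
\begin{description}
\item[(a)] A helicoid, a Riemann minimal example, a doubly periodic Scherk surface or a KMR example.
\item[(b)] A catenoid.
\item[(c)] A singly periodic surface for which $\Sigma/\Gamma$ is a sphere with four or six Scherk ends. In these two cases $P$ has four or three double roots, respectively.
\end{description}
If $P$ has two double roots and four simple roots, then $\Sigma$ is a KMR example.
\end{proposition}

\begin{proof}
Since $C$ is not compact, $\Gamma$ has rank at most two. If $\Gamma=0$, then $\Sigma$ is a catenoid by (C). Assume that $\Gamma\neq0$.

Place a root of multiplicity $m\ge2$ at $z=0$ and expand $\Phi_P$ there. For $m=2$ the ends over this root are of Scherk type. For $m=3$ there is one end, and it is planar. For $m=4$ the third component of $\Phi_P$ has a simple pole, so by (B) the ends are helicoidal. For $m\geq5$ the third component has a pole of order at least two, which (B) excludes. By (B), all multiple roots have the same multiplicity $m\in\{2,3,4\}$.

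Suppose that $m=4$. A single quadruple root would give exactly two ends with the same normal, contrary to (B). So there are two quadruple roots, and they are antipodal. Then $\Sigma$ is an embedded, periodic associate of the catenoid, hence a helicoid.

Suppose that $m=3$. The number of ends is even, so there are two triple roots and two simple roots. Then $C$ is a torus with two planar ends, and $\Sigma$ is a Riemann minimal example.

Finally, suppose that $P$ has $k$ double roots. If $k=4$, then $C$ is a sphere with four ends. So $\Sigma$ is a doubly periodic Scherk surface or is as in (c).

If $k\le3$, then the loops around the double roots give $k$ independent classes in $H_1(\ov M_n,\Z)$. The image of $H_1(C,\Z)$ is their orthogonal, of rank $6-k$. Each of these loops $\gamma$ has non-zero period, so $\cK_n\cap\gamma^\perp$ has rank two by Lemma~\ref{lem:lattice}. This group contains all cycles of $C$ with zero period. Hence $\Gamma$ has rank at least $4-k$, and so $k\ge2$.

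If $\Gamma$ has rank two, then the inversion $\iota$ exchanges the top and the bottom ends. Thus there are $k$ top ends, and all ends are parallel. By (B), $k=2$, and $\Sigma$ is a KMR example. If $\Gamma$ has rank one, then $k=3$ and we are in case (c).
\end{proof}

\subsection{The flux lattices in cases (b) and (c).}

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\cL(P_n)$.

\begin{lemma}\label{lem:cat}
In case {\rm (b)}, $\lambda_2/\lambda_1\to\infty$.
\end{lemma}

\begin{proof}
After a similarity we have $P=z^4$. Then
\[
P_n=c_nA_n(z)\prod_{j=1}^4(1-b_{j,n}z),
\]
where $c_n\to1$, $b_{j,n}\to0$, and $A_n$ is a monic quartic whose roots tend to $0$. The waist $\alpha$ of the catenoid lies in $\cK_n$, and $\oint_\alpha\Phi$ converges to a non-zero multiple of $(0,0,1)$. It suffices to prove that the flux tends to infinity, uniformly on $\cK_n-\Z\alpha$.

Fix a small $\eta>0$. The part $E_+$ of $\ov M_n$ over $\{|z|\le\eta\}$ can be identified with a part of the elliptic curve $y^2=c_nA_n(z)$. On $E_+$, the form $dz/y$ agrees with the corresponding holomorphic form $\omega$ of the elliptic curve up to a factor $1+o(1)$.

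In the flat metric $|\omega|$, the complement of $E_+$ consists of two almost round disks of radius about $1/\eta$. They lie in disjoint, embedded, almost round disks whose radii tend to infinity. Hence the shortest non-zero period of $\omega$ tends to infinity. Moreover, a homology class of the elliptic curve with period $p_+$ has a representative $\gamma_+\subset E_+$ of length at most $2|p_+|$, obtained by pushing a closed geodesic off the two disks. Along this curve,
\[
\oint_{\gamma_+}\Phi=p_+\,(1,i,0)+O(\eta|p_+|).
\]
The same holds over $\{|z|\ge1/\eta\}$, with curves $\gamma_-$, periods $p_-$, and the vector $(1,-i,0)$.

Every $\mu\in\cK_n$ is orthogonal to $\alpha$, so it has the form $\gamma_++\gamma_-+j\alpha$. The vectors $(1,i,0)$, $(1,-i,0)$, $(0,0,1)$ are linearly independent. So for $\eta$ small and $n$ large,
\[
|\Flux(\mu)|=\Big|\oint_\mu\Phi\,\Big|\ \geq\ c\,(|p_+|+|p_-|)
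\]
for some constant $c>0$. The right-hand side tends to infinity unless $\mu\in\Z\alpha$.
\end{proof}

In case (c), write $\Gamma=\Z t$. A loop around an end, oriented as a boundary of the compact part of $C$, has $\oint\Phi_P=\pm t+iu$. Here $u$ is orthogonal to $t$, has the same length as $t$, and points along the end. The signs alternate as one goes around the axis, because $\Sigma$ separates $\R^3$.

Let $V\subset H_1(\ov M_n,\Z)$ be the subgroup spanned by these loops. It is generated by three disjoint curves with connected complement. So it is primitive, has rank three, and is its own orthogonal. Put $\cK'=V\cap\cK_n$, which has rank two.

\begin{lemma}\label{lem:tower}
In case {\rm (c)}, the fluxes of the classes in $\cK'$ converge to a lattice $L'$ in the plane $t^\perp$, while the flux tends to infinity uniformly on $\cK_n-\cK'$. In particular $\lambda_3/\lambda_2\to\infty$. Furthermore:
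\begin{enumerate}
\item With four ends, $L'$ has an orthogonal basis.
\item With six ends, let $\gamma_1,\gamma_2,\gamma_3$ be the loops with period $t$, and let $u_1,u_2,u_3$ be their fluxes. Then $u_1-u_2,\ u_2-u_3$ is a basis of $L'$, and the triangle $u_1u_2u_3$ has no obtuse angle.
\end{enumerate}
\end{lemma}

\begin{proof}
With four ends, let $\gamma_1,\dots,\gamma_4$ be the loops in cyclic order, and let $R_j=\oint_{\gamma_j}\Phi_P$. Then $\gamma_1+\gamma_2,\ \gamma_2+\gamma_3$ is a basis of $\cK'$. The $R_j$ are pairwise non-proportional null vectors with sum zero. For the complex bilinear product, $R_1+R_2$ and $R_2+R_3$ are therefore not null, and
\[
\langle R_1+R_2,R_2+R_3\rangle=\tfrac12\langle R_4,R_4\rangle=0 .
\]
This proves item~1.

With six ends, $\gamma_1-\gamma_2,\ \gamma_2-\gamma_3$ is a basis of $\cK'$. The $u_j$ are three distinct points of a circle centered at the origin. The other three ends are the images of these under $\iota$, and they point in the directions $-u_j$. Since the two kinds of ends alternate, the $u_j$ do not lie in an open half-plane. This proves item~2.

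In both cases $\cK'=\cK_n\cap\gamma_1^\perp$, as the first group is primitive, is contained in the second, and has the same rank. Let $\mu_\xi\in\cK_n-\cK'$. Then $\langle\xi,\Per(\gamma_1)\rangle$ is a non-zero integer. The loop $\gamma_1$ is the core of an annulus in $\ov M_n$ whose modulus $m_n$ tends to infinity. The length-area inequality on this annulus gives
\[
1\le\langle\xi,\Per(\gamma_1)\rangle^2\le\frac1{m_n}\int_{\ov M_n}|\nabla\langle\xi,X\rangle|^2=\frac1{m_n}\langle\xi,S_n\xi\rangle .
\]
Since $\Sigma$ is not flat, $S_n\ge cI$ for some $c>0$. So $\langle\xi,S_n\xi\rangle\le|S_n\xi|^2/c$, and therefore $|\Flux(\mu_\xi)|^2\geq c\,m_n$.
\end{proof}

\section{Limits with an orientation reversing translation.}\label{sec:reversing}

\begin{proposition}\label{prop:meeks}
In case {\rm (a)} of Proposition~\ref{prop:types}, $P_n\in\cV$ for all large $n$.
\end{proposition}

\begin{proof}
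Let $w$ be an orientation reversing translation of $\Sigma$. Then $2w\in\Gamma$, and we choose $w_n\to w$ with $2w_n\in\Lambda_n$. We will prove that $M_n+w_n=M_n$ for large $n$. By the convergence, $w_n$ then reverses the orientation, and so $P_n$ is real.

Fix small disks in the sphere around the multiple roots of $P$. Call the part of $M_n$ whose normal lies outside these disks the {\it core}. In $\ov M_n$ it has one or two components, near which $M_n$ converges to $\Sigma$ or to $-\Sigma$. Both limits are invariant under $w$.

Let $\Gamma_n\subset\Lambda_n$ be the subgroup that converges to $\Gamma$. By Lemma~\ref{lem:limit}, distinct components of the core in $\R^3/\Gamma_n$ are at mutual distances that tend to infinity. On larger and larger neighborhoods of the core, $M_n+w_n$ is the normal graph over $M_n$ of a $\Lambda_n$-invariant function $u_n$. These functions tend to zero on compact sets.

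\medskip\noindent{\it Step 1. There are neighborhoods $U_n$ of the core, of fixed size, and a constant $c$ with the following property. On any other neighborhood of the core of fixed size, $|u_n|\le c\max_{U_n}|u_n|$ for large $n$.}

\medskip
First let $\Sigma$ be a helicoid or a Riemann minimal example. Then $\Gamma_n=\Z t_n$, and we may take $w_n=t_n/2$. Project $M_n/\Gamma_n$ to a plane along $t_n$. The components of the core project into disjoint disks of a fixed radius. Over the complement $\Omega$ of these disks, the normal of $M_n$ is close to the normals at the ends of $\Sigma$. So the projection is a proper local diffeomorphism over $\Omega$, hence a covering.

Over $\Omega$, the surface $M_n$ is therefore locally an ordered family of graphs $h_j$, $j\in\Z$, in the direction of $t_n$. The covering has two sheets, as it does near $\partial\Omega$. So, with $t_n$ as the unit of height, $h_{j+2}=h_j+1$. The difference
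\[
h_j+\tfrac12-h_{j+1}
\]
is then a well-defined, periodic function on the covering. It is a difference of two solutions of the minimal surface equation, so its absolute value is largest over $\partial\Omega$. Near the core it is comparable to $|u_n|$, with a constant that depends only on the angle between $t_n$ and the ends. This proves Step~1 in this case.

Now let $\Sigma$ be doubly periodic. After small rotations, $\Gamma_n$ is horizontal, and so is $w_n$. The components of the core lie in disjoint horizontal slabs of fixed width. Consider the region between two consecutive slabs. In it, $M_n$ is transverse to the horizontal planes, and its normal stays close to the normals of the ends that enter from below.

Project this region along a horizontal direction transverse to those ends. The components of $M_n$ become an ordered family of periodic graphs $h_j$, $j\in\Z$, over one strip. The components of $M_n+w_n$ are graphs $h_j'$ over the same strip, where $h'_j$ is the translate of $h_j$.

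The translation $2w_n$ takes $h_j$ to $h_{j+2k}$ for some fixed $k$. Near each edge of the strip, $w_n$ almost preserves $M_n$ and shifts the index by a constant. Applying it twice shows that this constant is $k$ at both edges. So $h_j'-h_{j+k}$ is comparable to $|u_n|$ near both edges, and the maximum principle applies as before. This completes Step~1.

\medskip\noindent{\it Step 2. Conclusion.}

\medskip
Let $\varepsilon_n=\max_{U_n}|u_n|$. If $\varepsilon_n=0$, then $M_n+w_n=M_n$ by analyticity. Suppose that $\varepsilon_n>0$ along a subsequence. By Step~1 and elliptic estimates, a further subsequence of $u_n/\varepsilon_n$ converges to a bounded Jacobi function $u$ on $\Sigma/\Gamma$. After replacing $\Sigma$ by $-\Sigma$ if necessary, $u\ne0$.

Being bounded, $u$ extends across the ends to a solution of $\Delta u+|\nabla N|^2u=0$ on the compactification of $C$. On this surface, $N$ either has degree one or has four branch values. In the second case the branch values form two antipodal pairs, because $N(p+w)=-N(p)$. In both cases (D) applies, so $u$ is linear. In particular,
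\[
u(p+w)=-u(p).
\]

On the other hand, let $p\in M_n$, and write $p+w_n=q+u_n(q)N(q)$ with $q\in M_n$. Then $N(q)=-N(p)+o(1)$. The point $p+u_n(p)N(p)$ lies on $M_n+w_n$, and $2w_n\in\Lambda_n$. So its translate by $w_n$, which is
\[
q+u_n(q)N(q)+u_n(p)N(p),
\]
lies on $M_n$. Hence $u_n(q)-u_n(p)=o(\varepsilon_n)$, and in the limit $u(p+w)=u(p)$. Thus $u=0$, a contradiction.
\end{proof}

\section{Counting the surfaces with a given flux lattice.}\label{sec:weight}

Let $\cG$ be the set of non-zero octics that are limits of sequences in $\cE$ as in case (a). By Proposition~\ref{prop:meeks}, every point of $\cG$ is real and is the center of a ball $B\subset\cO$ such that
\begin{equation}\label{eq:ball}
\cE\cap B\subset\cV .
\end{equation}

\begin{lemma}\label{lem:proper}
Let $P_n\in\cE$, and suppose that $\cL(P_n)$ converges in $\fL$. Then, along a subsequence, either $P_n$ converges in $\cE$ or $P_n/\|P_n\|$ converges to a point of $\cG$.
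\end{lemma}

\begin{proof}
We may assume that $P_n/\|P_n\|\to P$. The ratios of the successive minima of $\cL(P_n)$ are bounded, so Lemmas~\ref{lem:cat} and~\ref{lem:tower} exclude cases (b) and (c). Thus $P\in\cG$ or $P\in\cO_0$. In the second case $P\in\cE$, and the rescaled lattices converge to $\cL(P)$. So $\|P_n\|$ has a positive, finite limit.
\end{proof}

\begin{lemma}\label{lem:finite}
Every point of $\cE$ is isolated in its fiber under $\Pi$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:local}, each fiber of $\cL$ is a closed, complex analytic subset of $\cO_0$. Let $Z$ be the union of its components of positive dimension. Since $\cV$ is totally real, $Z-\cV$ is dense in $Z$. By Lemma~\ref{lem:proper} and (\ref{eq:ball}), the set $Z-\cV$ has compact closure in $\cO_0$. So $Z$ is a compact analytic subset of $\C^9$ without isolated points, and it must be empty.
\end{proof}

Hence $\Pi$ is a finite branched covering near each $P\in\cE$. Its local degree $d(P)$ is at least one, and equals one exactly at the regular points.

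Near a point of $\cV$, the map $\Pi$ takes real octics to real matrices, and so it takes $P^*$ to $\ov{\Pi(P)}$. Define
\[
J(P)=\det\left(\dot P\longmapsto d\Pi_P(\dot P)\,\Pi(P)^{-1}\right),\qquad P\in\cV,
\]
using fixed bases of the real octics and of the real $3\times3$ matrices. This does not depend on the basis of $\cK$, so $J$ is a real analytic function on $\cV$. It vanishes exactly where $d>1$.

\begin{lemma}\label{lem:sign}
After changing the orientation of one of the fixed bases if necessary, $J\ge0$ at all points of $\cV$ in a neighborhood of $\cG$.
\end{lemma}

\begin{proof}
Let $B$ be a ball as in (\ref{eq:ball}), and let $P\in\cV\cap B$. If $Q\ne0$ is a small real octic, then $P+iQ\notin\cE$, and so $\Im\,\Pi(P+iQ)\neq0$. This holds locally uniformly in $P$. Therefore the local degree at $Q=0$ of the map
\[
Q\longmapsto\Im\,\Pi(P+iQ)\,\Pi(P)^{-1}
\]
is a locally constant function of $P$. It equals the sign of $J(P)$ whenever $J(P)\ne0$.

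The set $\cV\cap B$ is connected, being a real ball with a subset of codimension two removed. So $J$ does not change sign on it, and $J$ does not vanish identically by Lemma~\ref{lem:finite}. This defines a locally constant sign on $\cG$, and it remains to show that $\cG$ is connected.

Let $\cG_0$ be the connected set of octics $\ell_1^2\ell_2\ell_3$ with pairwise non-proportional factors. Each of them is a limit of points of $\cV$, so $\cG_0\subset\cG$ by the last sentence of Proposition~\ref{prop:types}. Every real octic with a multiple root lies in the closure of $\cG_0$. Hence $\cG_0\subset\cG\subset\ov{\cG_0}$, and $\cG$ is connected.
\end{proof}

From now on the sign of $J$ is fixed by Lemma~\ref{lem:sign}. For $P\in\cV$, let $d_\R(P)$ be the local degree at $P$ of the real map $\Pi|_\cV$, with the orientations for which a regular point contributes the sign of $J$.

\begin{definition}
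The {\it weight} of $P\in\cE$ is
\[
\omega(P)=\begin{cases} d(P)&\mbox{if }P\notin\cV,\\ d(P)-d_\R(P)&\mbox{if }P\in\cV.\end{cases}
\]
\end{definition}

Local degrees are additive. So for every real matrix $F$ close to $\Pi(P)$, the weight of $P$ is the sum of the weights of the points near $P$ where $\Pi=F$.

Let $P\in\cV$ and let $F$ be a regular value. Then $\omega(P)$ is the number of non-real preimages of $F$ near $P$, plus twice the number of real preimages with $J<0$. The non-real preimages come in conjugate pairs. So $\omega$ is even and non-negative on $\cV$.

The inequality of Eisenbud and Levine~\cite{el} states that $|d_\R|\le d^{\,1-1/m}$ for a finite real analytic germ in $m$ variables. Thus $\omega(P)>0$ whenever $J(P)=0$. It follows that the set of points of positive weight is
\[
\cX=(\cE-\cV)\ \cup\ \{P\in\cV\mid J(P)\le0\}.
\]
By additivity, its complement is open in $\cE$. By (\ref{eq:ball}) and Lemma~\ref{lem:sign}, the weight vanishes near $\cG$. In particular $J>0$ there, and
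\begin{equation}\label{eq:away}
\mbox{no sequence in $\cX$ converges to a point of $\cG$.}
\end{equation}

\begin{proposition}\label{prop:count}
The map $\cL\colon\cX\to\fL$ is proper and has finite fibers. The total weight
\[
W=\sum_{\cL(P)=L}\omega(P)
\]
does not depend on the lattice $L$.
\end{proposition}

\begin{proof}
The set $\cX$ is closed in $\cE$ and invariant under homotheties. So properness follows from Lemma~\ref{lem:proper} and (\ref{eq:away}). The fibers are then finite by Lemma~\ref{lem:finite}.

By properness, all points of $\cX$ whose flux lattice is close to $L$ lie near the fiber over $L$. Additivity shows that the total weight is locally constant, and $\fL$ is connected.
\end{proof}

\section{Uniqueness for long hexagonal flux lattices.}\label{sec:hex}

In this section we prove Assertion~\ref{ass}. Let $h_n\to\infty$, and let $P_n\in\cX$ have flux lattice $L_{h_n}$.

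\subsection{The limit is a symmetric saddle tower.}

Pass to a subsequence along which $P_n/\|P_n\|$ converges. The successive minima of $L_{h_n}$ are $1,1,h_n$, so the limit has a multiple root. Case (a) is excluded by (\ref{eq:away}), and case (b) by Lemma~\ref{lem:cat}. So we are in case (c).

By Lemma~\ref{lem:tower}, the fluxes of the classes in $\cK'$ form the horizontal part of $L_{h_n}$, and $\|P_n\|$ has a positive, finite limit. Thus $P_n$ itself converges, and $L'$ is the horizontal hexagonal lattice of side one. This lattice has no orthogonal basis, so the limit has six ends.

The triangle $u_1u_2u_3$ has area $\sqrt3/4$ and sides of length at least one. Its largest angle lies between $\pi/3$ and $\pi/2$. If $a,b$ are the sides adjacent to that angle, the area is at least $ab\sqrt3/4$. So the triangle is equilateral of side one, and it is centered at the origin. We may take $t=(0,0,1/\sqrt3)$. There are two possibilities for the set $\{u_1,u_2,u_3\}$, and the rotation by $\pi/3$ exchanges them.

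The three double roots of the limit lie on the equator. The octics near the limit can be written uniquely as
\[
E(z)\prod_{j=1}^3\left((z-z_j)^2-s_j\right),\qquad \deg E\le2,
\]
and $(E,z_j,s_j)$ are holomorphic coordinates. The periods $R_j=\oint_{\gamma_j}\Phi$ are holomorphic functions of these coordinates. When $s=(s_1,s_2,s_3)=0$,
\begin{equation}\label{eq:res}
R_j=\frac{2\pi i\,v(z_j)}{\sqrt{E(z_j)}\ \prod_{k\neq j}(z_j-z_k)} .
\end{equation}
A quadratic polynomial is determined by its values at three points. So (\ref{eq:res}) shows that the vectors $R_j=t+iu_j$ determine the limit.

Hence there are only two possible limits $P^+$ and $P^-$, and the rotation by $\pi/3$ exchanges them. They are not real, since they have an odd number of double roots. So $P_n\notin\cV$ for large $n$.

\subsection{Local uniqueness.}

Suppose that $P_n\to P^+$; the other case is identical. For large $n$,
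\begin{equation}\label{eq:short}
R_1-R_2=i(u_1-u_2),\qquad R_2-R_3=i(u_2-u_3),
\end{equation}
because the left-hand sides lie in $iL'$ and converge.

By (\ref{eq:res}), the map $(E,z_j)\mapsto(R_1,R_2,R_3)$ at $s=0$ is a local biholomorphism onto the triples of null vectors. Consider a variation of such a triple that fixes the two differences in (\ref{eq:short}). It moves each $R_j$ by the same vector, and this vector is orthogonal to all three $R_j$. Since they are linearly independent, the variation vanishes.

Thus $R_1-R_2$, $R_2-R_3$ and $s$ are holomorphic coordinates near $P^+$. On the set where (\ref{eq:short}) holds, everything is a holomorphic function of $s$.

Let $\alpha\in\cK_n$ be a class with flux $\pm(0,0,h_n)$. It generates $\cK_n/\cK'$. The common period of the $\gamma_j$ is primitive in $\Lambda_n$, by item~2 of Lemma~\ref{lem:limit}. So Lemma~\ref{lem:lattice} shows that the three numbers $\alpha\cdot\gamma_j$ are all $1$ or all $-1$. As $V$ is its own orthogonal, these numbers determine $\alpha$ up to an element of $V$.

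The Picard--Lefschetz formula now gives, after changing the sign of $\alpha$ if necessary,
\[
\oint_\alpha\Phi=\sum_{j=1}^3\tau_jR_j(s)+H(s),\qquad s_j=e^{2\pi i\tau_j}.
\]
Here $H$ is holomorphic near $s=0$ and independent of $n$. The ambiguity by $V$ has been absorbed in the choice of the logarithms $\tau_j$.

Let $R(s)$ be the matrix with columns $R_j(s)$. The last period condition reads
\begin{equation}\label{eq:long}
\tau=R(s)^{-1}\big(\pm i\,(0,0,h_n)-H(s)\big).
\end{equation}
Since $s\to0$ and $R_1(0)+R_2(0)+R_3(0)=(0,0,\sqrt3)$, we obtain
\[
\tau_j=\pm ih_n\left(\tfrac1{\sqrt3}+o(1)\right).
\]
As $|s_j|<1$, the sign is positive. So $\tau$ lies in the convex set $\{\Im\,\tau_j\ge h_n/2,\ j=1,2,3\}$.

On this set $|s_j|\le e^{-\pi h_n}$. Hence the derivative of the right-hand side of (\ref{eq:long}) with respect to $\tau$ is $O(h_ne^{-\pi h_n})$. So for large $n$, equation (\ref{eq:long}) has at most one solution there, and this solution is non-degenerate. Since $R_1-R_2$, $R_2-R_3$ and $\tau$ are local coordinates at $P_n$, the octic $P_n$ is a regular point of $\Pi$.

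We have shown the following for large $h$. Every point of $\cX$ with flux lattice $L_h$ is close to $P^+$ or $P^-$, is not real, and is a regular point of $\Pi$. There is at most one such point near each of $P^+$ and $P^-$. The rotation by $\pi/3$ preserves $L_h$ and exchanges $P^+$ with $P^-$, so it exchanges these points. This proves Assertion~\ref{ass}. \hfill$\Box$

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:class}.}\label{sec:proofs}

By Assertion~\ref{ass} and Proposition~\ref{prop:count}, $W\le2$. The H surfaces of Schwarz are embedded~\cite{kar}, and their octics are multiples of
\[
z(z^3-a^3)(z^3-a^{-3}),\qquad 0<a<1.
\]
These octics are not real. The two orientations of an H surface have the same flux lattice, so $W\geq2$. Thus $W=2$.

The weight is at least two on $\cX\cap\cV$. The other points of $\cX$ come in pairs $P,P^*$ with the same flux lattice. So for every lattice $L$, exactly one of the following holds.
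\begin{itemize}
\item The fiber of $\cL|_\cX$ over $L$ is a single Meeks surface with $J\le0$.
\item The fiber is a single pair $\{P,P^*\}$ outside $\cV$, and $d(P)=1$.
\end{itemize}
In both cases the fiber describes one unoriented surface $M_L$. This proves Theorem~\ref{thm:main} and the first statement of Theorem~\ref{thm:class}.

The induced map $\cX/*\to\fL$ is a continuous, proper bijection, hence a homeomorphism. So $M_L$ depends continuously on $L$. In the second case $\Pi$ is a local biholomorphism at $P$. So this case holds on an open set of lattices, and there $M_L$ is real analytic in $L$. This completes the proof of Theorem~\ref{thm:class}. \hfill$\Box$

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Both $\cV$ and $\cX/*$ are path connected, and every surface lies in one of them. So item~1 will follow if $\cX$ meets $\cV$.

Suppose that it does not. Then $\cL\colon\cX\to\fL$ is a two-sheeted covering. Its pull-back to $GL_3^+(\R)$ is trivial, because $GL_3^+(\R)$ retracts onto $SO(3)$ and rotations act on $\cX$. So the monodromy is a homomorphism $SL_3(\Z)\to\Z/2$, which is trivial since $SL_3(\Z)$ is perfect. However, rotating $L_h$ through the angles from $0$ to $\pi/3$ is a loop in $\fL$, and by Assertion~\ref{ass} it exchanges the two sheets. This contradiction proves item~1.

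For item~2, let $g$ be a linear isometry that preserves the flux lattice of $M$. Then $gM$ lies outside the Meeks family and has the same flux lattice. By Theorem~\ref{thm:main}, it is a translate of $M$.

The gyroid lies outside the Meeks family, and its lattice $\Lambda$ is body-centered cubic. By symmetry, its matrix $S$ is a multiple of the identity. So its flux lattice $S\Lambda^*$ is face-centered cubic, and Theorem~\ref{thm:main} gives the first part of item~3.

An H surface has a vertical rotation of order three and a horizontal plane of symmetry. Hence its flux lattice is similar to some $L_h$, with $h$ continuous in $a$. As $a\to0$, the normalized octics tend to a multiple of $z^4$. By Proposition~\ref{prop:meeks} the limit is a vertical catenoid, and $h\to0$ by Lemma~\ref{lem:cat}. As $a\to1$, the limit has three double roots, and $h\to\infty$ by Lemma~\ref{lem:tower}. So every $h>0$ occurs, and Theorem~\ref{thm:main} completes the proof.
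\end{proof}

\begin{thebibliography}{99}

\bibitem{chen} H.~Chen. Existence of the tetragonal and rhombohedral deformation families of the gyroid. {\it Indiana Univ. Math. J.} 70 (2021).

\bibitem{cw1} H.~Chen and M.~Weber. An orthorhombic deformation family of Schwarz' H surfaces. {\it Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{cw2} H.~Chen and M.~Weber. A new deformation family of Schwarz' D surface. {\it Trans. Amer. Math. Soc.} 374 (2021).

\bibitem{el} D.~Eisenbud and H.~I. Levine. An algebraic formula for the degree of a $C^\infty$ map germ (with an appendix by B.~Teissier). {\it Ann. of Math.} 106 (1977).

\bibitem{es} N.~Ejiri and T.~Shoda. The Morse index of a triply periodic minimal surface. {\it Differential Geom. Appl.} 58 (2018).

\bibitem{fh} A.~Fogden and S.~T. Hyde. Continuous transformations of cubic minimal surfaces. {\it Eur. Phys. J. B} 7 (1999).

\bibitem{gbw} K.~Gro{\ss}e-Brauckmann and M.~Wohlgemuth. The gyroid is embedded and has constant mean curvature companions. {\it Calc. Var. Partial Differential Equations} 4 (1996).

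\bibitem{hm} D.~Hoffman and W.~H. Meeks III. The strong halfspace theorem for minimal surfaces. {\it Invent. Math.} 101 (1990).

\bibitem{jm} L.~P. Jorge and W.~H. Meeks III. The topology of complete minimal surfaces of finite total Gaussian curvature. {\it Topology} 22 (1983).

\bibitem{kar} H.~Karcher. The triply periodic minimal surfaces of Alan Schoen and their constant mean curvature companions. {\it Manuscripta Math.} 64 (1989).

\bibitem{kps} M.~Koiso, P.~Piccione and T.~Shoda. On bifurcation and local rigidity of triply periodic minimal surfaces in $\R^3$. {\it Ann. Inst. Fourier} 68 (2018).

\bibitem{lhm} H.~Lazard-Holly and W.~H. Meeks III. Classification of doubly-periodic minimal surfaces of genus zero. {\it Invent. Math.} 143 (2001).

\bibitem{ll} S.~Lidin and S.~Larsson. Bonnet transformation of infinite periodic minimal surfaces with hexagonal symmetry. {\it J. Chem. Soc. Faraday Trans.} 86 (1990).

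\bibitem{lr} F.~J. L\'opez and A.~Ros. On embedded complete minimal surfaces of genus zero. {\it J. Differential Geom.} 33 (1991).

\bibitem{me} W.~H. Meeks III. The theory of triply periodic minimal surfaces. {\it Indiana Univ. Math. J.} 39 (1990).

\bibitem{mpr98} W.~H. Meeks III, J.~P\'erez and A.~Ros. Uniqueness of the Riemann minimal examples. {\it Invent. Math.} 133 (1998).

\bibitem{mpr15} W.~H. Meeks III, J.~P\'erez and A.~Ros. Properly embedded minimal planar domains. {\it Ann. of Math.} 181 (2015). arXiv:1306.1690.

\bibitem{mr89} W.~H. Meeks III and H.~Rosenberg. The global theory of doubly periodic minimal surfaces. {\it Invent. Math.} 97 (1989).

\bibitem{mr93} W.~H. Meeks III and H.~Rosenberg. The geometry of periodic minimal surfaces. {\it Comment. Math. Helv.} 68 (1993).

\bibitem{mr08} W.~H. Meeks III and H.~Rosenberg. Maximum principles at infinity. {\it J. Differential Geom.} 79 (2008).

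\bibitem{mor} S.~Montiel and A.~Ros. Schr\"odinger operators associated to a holomorphic map. In {\it Global Differential Geometry and Global Analysis (Berlin, 1990)}, Lecture Notes in Math. 1481, Springer, 1991.

\bibitem{prt} J.~P\'erez, M.~M. Rodr\'\i guez and M.~Traizet. The classification of doubly periodic minimal tori with parallel ends. {\it J. Differential Geom.} 69 (2005). arXiv:math/0501507.

\bibitem{pt} J.~P\'erez and M.~Traizet. The classification of singly periodic minimal surfaces with genus zero and Scherk-type ends. {\it Trans. Amer. Math. Soc.} 359 (2007).

\bibitem{asch} A.~H. Schoen. {\it Infinite periodic minimal surfaces without self-intersections.} NASA Technical Note D-5541, 1970.

\bibitem{sch} R.~Schoen. Uniqueness, symmetry, and embeddedness of minimal surfaces. {\it J. Differential Geom.} 18 (1983).

\bibitem{schw} H.~A. Schwarz. {\it Gesammelte Mathematische Abhandlungen}, volume~1. Springer, Berlin, 1890.

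\bibitem{tra} M.~Traizet. On the genus of triply periodic minimal surfaces. {\it J. Differential Geom.} 79 (2008).

\bibitem{wey} A.~G. Weyhaupt. Deformations of the gyroid and Lidinoid minimal surfaces. {\it Pacific J. Math.} 235 (2008).

\end{thebibliography}

\end{document}
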